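# Edge universality for random tensors: a necessary and sufficient condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Subag and Zeitouni proved that the maximum of a Gaussian form of degree $p\ge3$ on the sphere has Gumbel fluctuations of order one. For non-Gaussian coefficients, Sawhney and Sellke proved that the leading term, of order $N$, is universal. We show that the Gumbel law itself, with the Gaussian centering, holds for i.i.d. centered coefficients of variance one if and only if $y^{2p}\,\mathbb P(|J|>y)\to0$. Under this condition the highest local maxima also have the Gaussian Poisson limit. No assumption is made on the third moment.

## 1. Introduction and Main result

The largest eigenvalue of a Gaussian symmetric matrix has Tracy–Widom fluctuations. Soshnikov [12] extended this law to Wigner matrices with symmetrically distributed entries. Lee and Yin [9] found the exact condition on the off-diagonal entries, namely $y^4\,\mathbb P(|J|>y)\to0$. We consider the same question for tensors.

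Fix $p\ge3$. For $\alpha=(i_1,\dots,i_p)\in\{1,\dots,N\}^p$, set
$$H(\sigma)=H^J(\sigma)=\sum_\alpha J_\alpha M_\alpha(\sigma),\qquad M_\alpha(\sigma)=N^{-\frac{p-1}2}\sigma_{i_1}\cdots\sigma_{i_p},\tag{1.1}$$
on the sphere $S_N=\{\sigma\in\mathbb R^N:|\sigma|^2=N\}$. This is the pure spherical $p$-spin Hamiltonian. The number $N^{-1/2}\max H$ is the largest eigenvalue of the symmetrization of $J$, and for odd $p$ it is the injective norm of that tensor.

For standard Gaussian $J_\alpha$, Auffinger, Ben Arous and Černý [1] computed the mean number of critical points and showed that $\max H/N$ tends to an explicit constant $E_0$. Subag [13] carried out the second moment computation. Subag and Zeitouni [14] then found the fluctuations. There are explicit constants $c_p>0$ and $K_0$ such that, with $m_N=E_0N-\frac1{2c_p}\log N+K_0$,
$$\lim_{N\to\infty}\mathbb P\big(\max H-m_N\le u\big)=\exp\big(-c_p^{-1}e^{-c_pu}\big),\qquad u\in\mathbb R.\tag{1.2}$$
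Their proof relies on Gaussian structure throughout.

For Ising spins, universality of the leading term follows from the Lindeberg method [4, 5]. On the sphere a few coordinates can carry all the mass, and the corresponding result is much more recent. Sawhney and Sellke [11] proved that $\max H=E_0N+o(N)$ when the entries have a finite moment of order $2p$. We know of no earlier proof of (1.2) for a non-Gaussian law, including random signs.

Suppose that the maximizers are known to be delocalized. For $p=3$, the third order terms in a Lindeberg comparison still add up to order one, which is the size of the fluctuations. Such terms are usually excluded by assuming that the third moment vanishes; see [6] for a recent example in spin glasses. Yin [15], following an idea from [2], removed this assumption from the local circular law. He observed that the third order terms have odd degree in the entries of one row and column, so their expectation is much smaller than their size. We use this idea with a slice of the tensor in place of the row and column.

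**Definition 1.1.** An event holds *with high probability* (w.h.p.) if, for every $D>0$, its probability is at least $1-N^{-D}$ for large $N$.

Let $\iota=2$ for even $p$, where local maxima come in antipodal pairs, and $\iota=1$ for odd $p$. Define
$$\xi_N=\iota^{-1}\sum_{\sigma\text{ local maximum of }H}\delta_{H(\sigma)-m_N}.$$

**Theorem 1.2 (Edge universality).** *Let $p\ge3$, and let the $J_\alpha$ be i.i.d. with a fixed law of mean zero and variance one. Then (1.2) holds if and only if*
$$\lim_{y\to\infty}y^{2p}\,\mathbb P(|J_\alpha|>y)=0.\tag{1.3}$$
*Under (1.3), $\xi_N$ converges in distribution, in the vague topology, to the Poisson process with intensity $e^{-c_pu}\,\mathrm du$.*

Remark: Neither the third nor the fourth moment shifts the centering. The Gaussian limit is an input to our proof, and the results we quote from [1, 14] are stated in Section 5.1.

## 2. Proof of Theorem 1.2

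Throughout, $R=(\log N)^2$ and $\eta=1/(100p)$. We write $\operatorname{Hess}$ for the Riemannian Hessian on $S_N$, and $\|X\|$ for the injective norm of a tensor $X$. The constants $c,C$ may change from line to line.

**Definition 2.1 (Admissible tensors).** Fix $K$ and a sequence $\varepsilon_N\to0$ with $\varepsilon_N\ge1/\log N$. A tensor $J$ is *admissible* if its entries are independent, centered, of variance one, and satisfy
$$\mathbb P(|J_\alpha|>y)\le Ky^{-2p}\quad(y>0),\qquad |J_\alpha|\le s_*:=\varepsilon_N\sqrt N.$$

All estimates below are uniform over admissible tensors. The class is closed under sign changes of entries and under entrywise mixtures.

Note: Let $G$ be the standard Gaussian tensor. Truncating its entries at $R$ and normalizing gives an admissible tensor, which w.h.p. equals $(1+O(N^{-D}))G$ for every $D$. We denote both by $G$.

**Definition 2.2 ($\Psi$ and $H_\lambda$).** Fix a smooth nondecreasing function $\vartheta$ that equals $0$ on $(-\infty,0]$ and $2$ on $[1,\infty)$. Let $\varphi$ be the even function with $\varphi(0)=0$ and $\varphi''(u)=\vartheta(|u|-R)$. Set
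$$\Psi(\sigma)=\sum_i\varphi(\sigma_i),\qquad H_\lambda=H+\lambda\Psi.$$

Thus $\Psi$ measures the mass on large coordinates. We have $\varphi'^2\le4\varphi$, and $\varphi(u)\ge u^2/8$ for $|u|\ge2R$. Hence $\sqrt\Psi$ is $1$-Lipschitz, and on $S_N$
$$0\le\Psi\le N,\qquad\|\operatorname{Hess}\Psi\|\le2,\qquad\sum_{i\in B}\sigma_i^2\le8\Psi+4R^2|B|\quad\text{for every }B.\tag{2.1}$$

**Definition 2.3 (Regularity and cells).** Given $\gamma,\varepsilon_0>0$, choose a constant $\rho>0$ small compared with $\varepsilon_0$, and put $\varepsilon_1=\gamma\rho^2/100$. We call $H$ *regular* if
$$|H|\le(E_0+\varepsilon_1)N\ \text{ on }S_N,\qquad\operatorname{Hess}H\le-\gamma\ \text{ wherever }H\ge(E_0-\varepsilon_0)N.$$
Its *cells* are the closed geodesic balls of radius $\rho\sqrt N/3$ around the local maxima with value at least $(E_0-2\varepsilon_1)N$.

By polarization, a regular $H$ has Euclidean derivatives of order $j$ bounded by $CN^{1-j/2}$. So $\operatorname{Hess}H\le-\gamma$ within distance $\rho\sqrt N$ of each center, and the centers are $\rho\sqrt N$-separated. In particular there are at most $e^{C_2N}$ cells. On the boundary of a cell $H\le(E_0-4\varepsilon_1)N$. Every component of $\{H\ge(E_0-2\varepsilon_1)N\}$ contains a center, and therefore lies in a cell. This gives the following property.

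**(P)** *Suppose $|W|\le\varepsilon_1N/2$ and $\|\operatorname{Hess}W\|\le\gamma/2$. Then $H+W$ has exactly one critical point in each cell, an interior maximum. Every local maximum of $H+W$ with value at least $(E_0-\varepsilon_1)N$ is one of these points.*

We can take $W$ to be $\lambda\Psi$, with $\lambda$ small, plus the effect of changing two entries within $[-s_*,s_*]$. The next two lemmas are proved in Section 5.

**Lemma 2.4 (Gaussian case).** *Let $J=G$. There are constants $\gamma',\varepsilon',\lambda'>0$ such that:*

*(a) $\xi_N$ converges to the Poisson process of Theorem 1.2, and its intensity has density at most $Ce^{-c_pu+c_p|u|/4}$ on $\mathbb R$.*

*(b) W.h.p., $\operatorname{Hess}H\le-\gamma'$ wherever $H\ge(E_0-\varepsilon')N$, and $H_{\lambda'}\le m_N+CR$ on $S_N$.*

*(c) For fixed $b\ge2c_p$, w.h.p. $\sum_\sigma e^{b(H_{\lambda'}(\sigma)-m_N)}\le e^{CbR}$, where the sum is over the local maxima of $H$.*

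**Lemma 2.5 (Macroscopic bounds).** *There are constants $\gamma,\varepsilon_0,\lambda_0,c_0,C_1>0$, depending only on $p$, such that for admissible $J$ the following hold w.h.p., with $\Delta_0=N^{1-c_0}$.*

*(a) $H$ is regular, and remains so if any two entries are changed within $[-s_*,s_*]$.*

*(b) $H_{\lambda_0}\le m_N+\Delta_0$ on $S_N$.*

*(c) For every $\Delta\ge\Delta_0$, at most $e^{C_1\Delta}$ cells contain a point with $H_{\lambda_0}\ge m_N-\Delta$.*

We decrease $\lambda_0$ so that $\lambda_0\le\min(\varepsilon_1/4,\gamma/8,\lambda'/2)$. We fix a constant $\beta\ge2c_p+2C_1+2$ with $\beta\varepsilon_1/2\ge C_2+1$.

Let $f_0\ge0$ be smooth and compactly supported, and let $\delta>0$. Let $0\le\chi\le1$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Define
$$f_N(u)=\big(f_0(u)+\delta e^{2\beta u}\big)\chi(uN^{-2\eta}),\qquad\Phi(J)=\exp\Big(-\sum_\sigma f_N(H(\sigma)-m_N)\Big).$$
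The sum is over the local maxima of $H$, and we set $\Phi=0$ if $H$ is not regular. Our main lemma is the following.

**Lemma 2.6.** *For admissible $J$ we have $|\mathbb E\Phi(J)-\mathbb E\Phi(G)|\le C_{f_0,\delta}N^{-2/5}$.*

*Proof of Theorem 1.2:* **1.** Let $J$ be admissible. By Lemma 2.4(a), $\mathbb E\Phi(G)$ converges to the corresponding Poisson expectation with test function $f_0+\delta e^{2\beta u}$. By Lemma 2.6, so does $\mathbb E\Phi(J)$.

The sum of $e^{2\beta u}$ over the Poisson process is finite almost surely. Taking $f_0=0$, we conclude that the sum of $e^{2\beta u}\chi(uN^{-2\eta})$ over the atoms of $\xi_N$ is tight. We may therefore let $\delta\to0$, and the Laplace functionals of $\xi_N$ converge. The same tightness prevents $\max H-m_N$ from escaping to $+\infty$, so (1.2) follows.

**2.** Assume (1.3). Choose $\varepsilon_N\to0$ so slowly that $N^p\,\mathbb P(|J_\alpha|>s_*/2)\to0$. Let $\mu$ and $\varsigma^2$ be the mean and variance of $J_\alpha\mathbf 1_{|J_\alpha|\le s_*/2}$, and let $\tilde J_\alpha$ be its standardization. Then $\tilde J$ is admissible, $|\mu|\le Cs_*^{1-2p}$ and $|1-\varsigma|\le Cs_*^{2-2p}$. With probability $1-o(1)$,
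$$|H^J-H^{\tilde J}|\le C|1-\varsigma|N+|\mu|N^{(p+1)/2}=o(1)\quad\text{on }S_N.$$
The difference is a form of degree $p$, so its Hessian is also $o(1)$. By (P), the conclusions for $\tilde J$ pass to $J$.

**3.** Suppose (1.3) fails, and put $A=3E_0p^{p/2}$. Along a subsequence, $N^p\,\mathbb P(|J_\alpha|>A\sqrt N)\ge c$. So with probability bounded below, some $\alpha$ with strictly increasing indices has $|J_\alpha|>A\sqrt N$. Take the first such $\alpha$.

The other entries indexed by $\{i_1,\dots,i_p\}^p$ are independent of this choice, and are at most $N^{1/4}$ with probability $1-o(1)$. A vector supported on these $p$ indices, with coordinates $\pm\sqrt{N/p}$ of suitable signs, then has $H\ge2E_0N$. Hence (1.2) fails. ∎

### 2.1 Basic strategy of proving Lemma 2.6

Suppose the coordinates of the high local maxima are at most $CN^\eta$. Then each derivative of $\Phi$ in an entry gains a factor of about $N^{-(p-1)/2}$. The third order terms in the Lindeberg comparison sum to about $N^{(3-p)/2}$, which is small for $p\ge4$.

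For $p=3$ we use parity. The reflection $\sigma_i\to-\sigma_i$ changes the signs of entries in the slices through $i$ and leaves $\Phi$ unchanged. The third order term is odd under a suitable reflection. Undoing the reflection in law involves only $O(N^2)$ of the $N^3$ entries, so the expectation of this term gains a factor of about $N^{-1}$.

It remains to prove delocalization. We add the reward $\lambda\Psi$ for large coordinates and compare with the Gaussian model a second time. Localized maxima produce large comparison errors, but these errors are much smaller than $\Psi$. They can be absorbed by slightly decreasing $\lambda$ along the interpolation.

## 3. Proof of Lemma 2.6

For a cell $x$ of $H$, let $h_x(\lambda)$ be the maximum of $H_\lambda$ on $x$. Define
$$F_\lambda=\log\Big(e+\sum_xe^{\beta(h_x(\lambda)-m_N)}\Big),\qquad0\le\lambda\le\lambda_0,\tag{3.1}$$
and put $F_\lambda=1$ if $H$ is not regular. Always $1\le F_\lambda\le CN$. The key input is the following lemma, proved in Section 4.

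**Lemma 3.1 (Delocalization).** *For admissible $J$, w.h.p. $F_{\lambda_0/4}\le N^\eta$.*

We also need derivative bounds. Put
$$t_\alpha(\sigma)=N^{-\frac{p-1}2}\prod_{l=1}^p(1+|\sigma_{i_l}|).$$

**Lemma 3.2.** *Let $H$ be regular, $x$ a cell, and $0\le\lambda\le\lambda_0$. For $|s|,|s'|\le s_*$, let $h(s,s')$ be the maximum of $H_\lambda+sM_\alpha+s'M_{\alpha'}$ on $x$, attained at $\sigma=\sigma(s,s')$. Then $h$ is convex and smooth, and*
$$|\partial_s^j\partial_{s'}^lh|\le C\,t_\alpha(\sigma)^jt_{\alpha'}(\sigma)^l,\qquad1\le j+l\le6.$$
*Moreover, $1/t_\alpha(\sigma)$ is $C$-Lipschitz in $s$.*

*Proof:* A maximum of affine functions is convex. At the current maximizer, use the chart $z\mapsto\sqrt{1-|z|^2/N}\,\sigma+z$, with $z\perp\sigma$. At $z=0$ the function being maximized has Hessian at most $-\gamma/2$, and its derivatives of orders $2$ to $7$ are bounded in operator norm. The derivatives of $M_\alpha/t_\alpha(\sigma)$ of orders $0$ to $7$ are also bounded there, and likewise for $\alpha'$.

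Implicit differentiation in the rescaled parameters $t_\alpha s$ and $t_{\alpha'}s'$ gives the bounds on $h$. It also gives $|\partial_s\sigma|\le Ct_\alpha$, and so $|\partial_s\log t_\alpha|\le Ct_\alpha$ almost everywhere. ∎

*Proof of Lemma 2.6:* **1. Derivatives of $\Phi$.** Let $H'$ be obtained from $H$ by changing the entries $\alpha,\alpha'$ within $[-s_*,s_*]$. By (2.1),
$$|H'-H|\le4\varepsilon_NN^{1-p/2}(4R^2+8\Psi)^{p/2}\le1+C\varepsilon_N\Psi.$$
Thus $H'+\lambda_0\Psi/8\le H_{\lambda_0/4}+1$. By Lemmas 2.5 and 3.1 and property (P), the following holds w.h.p. For all values of these two entries, $H'$ is regular and
$$\sum_\sigma\exp\beta\big(H'(\sigma)-m_N+\lambda_0\Psi(\sigma)/8\big)\le e^{2N^\eta},\tag{3.2}$$
where the sum is over local maxima of $H'$ with value at least $m_N-2N^{2\eta}$. Call this event $\Omega_{\alpha\alpha'}$. It depends only on the other entries. Define $\Omega_\alpha$ in the same way with one varying entry.

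By (3.2), every local maximum contributing to $\Phi$ has $\Psi\le CN^{2\eta}$. Hence $\max_i|\sigma_i|\le CN^\eta$, and
$$t_\alpha,\,t_{\alpha'}\le Ct_*,\qquad t_*=N^{-\frac{p-1}2+\frac1{100}}.$$
On $[-N^{2\eta},\infty)$ we have $|f_N^{(j)}|\le Cf_N$. By (3.2), the local maxima below $m_N-N^{2\eta}$ contribute at most $1$ to $\sum|f_N^{(j)}|$. Since $(1+y)^6e^{-y}$ is bounded for $y\ge0$, Lemma 3.2 gives
$$|\partial_\alpha^j\partial_{\alpha'}^l\Phi|\le Ct_*^{j+l}\quad\text{on }\Omega_{\alpha\alpha'},\qquad j+l\le6,\tag{3.3}$$
where $\partial_\alpha=\partial/\partial J_\alpha$. The same holds on $\Omega_\alpha$ with $l=0$.

**2. Replacement.** Replace the entries of $J$ by those of $G$ one at a time. All intermediate tensors are admissible, with bounded fourth moments. Let
$$\Xi_\alpha=\mathbf 1_{\Omega_\alpha}\,\partial_\alpha^3\Phi\big|_{J_\alpha=0}.$$
By Taylor's formula and (3.3), replacing the entry $\alpha$ changes $\mathbb E\Phi$ by at most
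$$C|\mathbb E\,\Xi_\alpha|+Ct_*^4+N^{-D}.\tag{3.4}$$
For $p\ge4$ we use $|\Xi_\alpha|\le Ct_*^3$ and $N^pt_*^3\le N^{-2/5}$. This proves the lemma in that case.

**3. Parity.** Let $p=3$, and let $X$ be the current intermediate tensor. Some index $i$ occurs an odd number of times in $\alpha$. Let $X^{(i)}$ be obtained by changing the sign of every entry in which $i$ occurs an odd number of times.

Then $H^{X^{(i)}}$ is $H^X$ composed with the reflection $\sigma_i\to-\sigma_i$. Both $\Phi$ and $\Omega_\alpha$ are invariant, while $X_\alpha$ changes sign. Therefore $\Xi_\alpha(X^{(i)})=-\Xi_\alpha(X)$, and
$$2\,\mathbb E\,\Xi_\alpha(X)=\mathbb E\,\Xi_\alpha(X)-\mathbb E\,\Xi_\alpha(X^{(i)}).$$
The two tensors differ in at most $3N^2$ entries, and the first two moments of corresponding entries agree. Replace these entries one at a time; the entry $\alpha$ itself plays no role. Taylor's formula and (3.3) with $j=l=3$ give
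$$|\mathbb E\,\Xi_\alpha|\le CN^2t_*^6+N^{-D}.$$
The sum of (3.4) over $\alpha$ is thus at most $CN^3(N^2t_*^6+t_*^4)\le N^{-9/10}$. ∎

## 4. Proof of Lemma 3.1

### 4.1 Changing one entry

At a localized maximum, a single entry can change the energy by much more than one. We therefore need a substitute for Taylor's formula. Put $q(y)=\min(y,y^3)$. Then $q(y)\le y^2$, $y\le1+q(y)$, and $q(ay)\le a^3q(y)$ for $a\ge1$.

**Lemma 4.1.** *Let $I$ be an interval, and let $x$ range over a finite set. Suppose $h_x:I\to\mathbb R$ is convex, $t_x:I\to(0,\infty)$, $|h_x^{(j)}|\le K_1t_x^j$ for $j=1,2,3$, and $1/t_x$ is $K_1$-Lipschitz, where $K_1\ge1$. For an integer $k\ge1$, put*
$$F(s)=\log\Big(e+\sum_xe^{h_x(s)}\Big),\qquad\langle g\rangle_s=e^{-F(s)}\sum_xg_xe^{h_x(s)},$$
$$\mathcal E(s)=F(s)^{k-1}\big\langle q\big((1+|s|)t(s)\big)\big\rangle_s.$$
*If $X,X'$ take values in $I$, have the same first two moments, and have third absolute moments at most $K_1$, then*
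$$|\mathbb EF(X)^k-\mathbb EF(X')^k|\le C_{k,K_1}\big(\mathbb E\,\mathcal E(X)+\mathbb E\,\mathcal E(X')\big).$$

*Proof:* For each $s_0\in I$ we construct a quadratic polynomial $P$ such that, for all $s\in I$,
$$|F(s)^k-P(s)|\le C\mathcal E',\qquad\mathcal E':=(1+|s|)^3\mathcal E(s_0)+(1+|s_0|)^3\mathcal E(s).\tag{4.1}$$
Since $\mathbb EP(X)=\mathbb EP(X')$, the lemma follows by taking $s_0$ to be an independent copy of $X'$.

Write $F_0=F(s_0)$, $F=F(s)$ and $Y=(1+|s|)(1+|s_0|)$. Then $|s-s_0|\le Y$, and
$$F_0^{k-1}\langle q(Yt)\rangle_{s_0}+F^{k-1}\langle q(Yt)\rangle_s\le\mathcal E'.$$
With $a=1/(4K_1)$, define
$$\mathcal S=\{x:Yt_x(s_0)\le a\}\ \subset\ \mathcal S_0=\{x:(1+|s_0|)t_x(s_0)\le a\}.$$
For a set $\mathcal T$, let $F_{\mathcal T}$ be the function obtained by freezing $h_x$ at $h_x(s_0)$ for $x\notin\mathcal T$. Let $P_{\mathcal T}$ be the second order Taylor polynomial of $F_{\mathcal T}^k$ at $s_0$. We take $P=P_{\mathcal S_0}$, which does not depend on $s$.

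**1.** For $x\in\mathcal S$, between $s_0$ and $s$, the function $t_x$ varies by a factor at most $2$ and $h_x$ varies by at most $1/2$. Taylor's formula and Hölder's inequality give
$$|F_{\mathcal S}(s)^k-P_{\mathcal S}(s)|\le CF_0^{k-1}\langle(Yt)^3\mathbf 1_{\mathcal S}\rangle_{s_0}\le C\mathcal E'.$$

**2.** Put $y=Yt(s_0)$ and $\mathcal D=\mathcal S_0\setminus\mathcal S$. Since $y>a$ on $\mathcal D$,
$$|P_{\mathcal S}(s)-P(s)|\le CF_0^{k-1}\big(\langle(y+y^2)\mathbf 1_{\mathcal D}\rangle_{s_0}+\langle y\mathbf 1_{\mathcal S_0}\rangle_{s_0}\langle y\mathbf 1_{\mathcal D}\rangle_{s_0}\big)\le CF_0^{k-1}\langle y^3\mathbf 1_{\mathcal S_0}\rangle_{s_0}.$$
The last expression is at most $C(1+|s|)^3\mathcal E(s_0)$.

**3.** It remains to compare $F^k$ with $F_{\mathcal S}(s)^k$. Let $\pi_0=\langle\mathbf 1_{\mathcal S^c}\rangle_{s_0}$ and $\pi=\langle\mathbf 1_{\mathcal S^c}\rangle_s$. Outside $\mathcal S$, both $Yt_x(s_0)$ and $Yt_x(s)$ are bounded below, because $1/t_x$ is Lipschitz. Hence $F_0^{k-1}\pi_0+F^{k-1}\pi\le C\mathcal E'$. Also,
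$$(1-\pi)e^F=e^{F_{\mathcal S}(s)}-\pi_0e^{F_0}.$$
If $\pi,\pi_0\le1/4$, this gives $|F-F_{\mathcal S}(s)|\le C(\pi+\pi_0)$. In this case $F$ and $F_0$ are comparable, and (4.1) follows.

Suppose instead that $\max(\pi,\pi_0)>1/4$. The condition $\pi_0\le1/4$ implies $F_0\le F+1$, and $\pi\le1/4$ implies $F\le F_0+1$. So in all cases $F^{k-1}+F_0^{k-1}\le C\mathcal E'$. Now $|F_{\mathcal S}(s)^k-F_0^k|\le CF_0^{k-1}$, and convexity of $F(\cdot)^k$ gives
$$|F^k-F_0^k|\le C\big(F^{k-1}\langle Yt\rangle_s+F_0^{k-1}\langle Yt\rangle_{s_0}\big)\le C\mathcal E'.\qquad∎$$

We use this lemma with the interpolation of Knowles and Yin [7]. Let $J^\theta$ have independent entries, equal to $J_\alpha$ with probability $\theta$ and to $G_\alpha$ otherwise. The $\theta$-derivative of an expectation is the sum over $\alpha$ of the effects of replacing $G_\alpha$ by $J_\alpha$. Conditioning on either choice multiplies the expectation of a nonnegative variable by at most $1/(\theta(1-\theta))$. Thus, when Lemma 4.1 applies to each entry,
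$$|\partial_\theta\mathbb EF^k|\le\frac C{\theta(1-\theta)}\sum_\alpha\mathbb E\,\mathcal E_\alpha,\tag{4.2}$$
with all quantities evaluated at $J^\theta$.

### 4.2 Summing the errors

A *fiber* is obtained by fixing all indices but one, and a *slice* by fixing one index.

**Lemma 4.2.** *Let $J$ be admissible and $Y_\alpha=1+|J_\alpha|$. W.h.p., for all $\sigma\in S_N$,*
$$\mathcal R(\sigma):=\sum_\alpha q\big(Y_\alpha t_\alpha(\sigma)\big)\le R^C\big(1+N^{-1/2}\Psi(\sigma)^{3/2}\big).$$

*Proof:* By Bernstein's inequality, w.h.p. the sum of $Y_\alpha^2$ over any fiber is at most $CRN$, and the sum of $Y_\alpha^3$ over any slice is at most $CRN^{p-1}$. Put $a_i=1+|\sigma_i|$ and $B=\{i:|\sigma_i|\ge2R\}$. Then $a_i\le3R$ outside $B$, $\sum_Ba_i^2\le C\Psi$, and $\sum_ia_i^2\le4N$. We count the indices of $\alpha$ with multiplicity.

**1.** Suppose at most one index lies in $B$. Using $q(y)\le y^3$ and the slice bound, these terms contribute at most
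$$R^CN^{-(p-1)/2}\sum_ia_i^3\le R^C(1+\Psi^{3/2}/N).$$

**2.** Suppose at least two indices lie in $B$ and at least one does not. Use $q(y)\le y^2$, and sum first over an index outside $B$. By the fiber bound, the contribution is at most
$$R^CN^{-(p-1)}\cdot N\cdot\Psi^2N^{p-3}=R^C\Psi^2/N.$$

**3.** For $\alpha\in B^p$, split $B$ into $O(\log N)$ classes according to the dyadic size of $a_i$. On a product $Q$ of classes, $t\le t_\alpha\le2^pt$, where $t$ takes one of $O(\log N)$ deterministic values. Moreover $t^2|Q|\le C\Psi^p/N^{p-1}$.

On $Q$ we have $q(Y_\alpha t_\alpha)\le CtX_\alpha$, where $X_\alpha=\min(Y_\alpha,tY_\alpha^2)$ and $\mathbb EX_\alpha\le Ct$. By Lemma 5.1 below, w.h.p. $\|X-\mathbb EX\|\le R^C\sqrt N$ for all these values of $t$. So $Q$ contributes at most
$$Ct^2|Q|+R^C\sqrt N\,t|Q|^{1/2}\le R^CN^{1-p/2}\Psi^{p/2}.$$
Since $p\ge3$ and $\Psi\le N$, all three contributions have the stated form. ∎

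### 4.3 Proof of Lemma 3.1

Fix $k$, and let $\mathcal Q(\theta,\lambda)=\mathbb EF_\lambda(J^\theta)^k$ for $\lambda\le\lambda_0/2$. Let $\langle\cdot\rangle$ denote the weighted average over cells associated with (3.1), with functions of $\sigma$ evaluated at the maximizer of $H_\lambda$ in each cell. Then
$$\partial_\lambda\mathcal Q=k\beta\,\mathbb E\big[F_\lambda^{k-1}\langle\Psi\rangle\big].\tag{4.3}$$

To vary the entry $\alpha$, use the cells of the Hamiltonian in which this entry is zero. This Hamiltonian is regular w.h.p. By (P), the two systems of cells give the same local maxima of $H_\lambda$ above $(E_0-\varepsilon_1)N$. By the choice of $\beta$, all other cells contribute at most $e^{-N}$ to the sum in (3.1). Lemma 3.2 verifies the hypotheses of Lemma 4.1. So (4.2) gives
$$|\partial_\theta\mathcal Q|\le\frac C{\theta(1-\theta)}\Big(\mathbb E\big[F_\lambda^{k-1}\langle\mathcal R\rangle\big]+N^{-D}\Big).$$

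By Lemma 2.5(c) and a dyadic sum, w.h.p. the cells with $h_x(\lambda)<m_N-\Delta_0$ have total weight at most $e^{-\Delta_0}$. On the remaining cells, Lemma 2.5(b) gives $\Psi\le4\Delta_0/\lambda_0$. There Lemma 4.2 yields $\mathcal R\le R^C+N^{-c_0/3}\Psi$. Using (4.3) and Hölder's inequality, we obtain
$$|\partial_\theta\mathcal Q|\le\frac{C_k}{\theta(1-\theta)}\Big(R^C\mathcal Q^{1-1/k}+N^{-c_0/3}\partial_\lambda\mathcal Q\Big).\tag{4.4}$$

Let $\theta_0=N^{-p-k-1}$. For $\theta_0\le\theta\le1-\theta_0$, put
$$\lambda(\theta)=\frac{\lambda_0}2-N^{-c_0/4}\int_{\theta_0}^\theta\frac{\mathrm dr}{r(1-r)}\ \ge\ \frac{\lambda_0}4.$$
Along this curve, the decrease in $\lambda$ absorbs the last term of (4.4). Hence $\mathcal Q^{1/k}$ increases by at most $C_kR^C\log N$. Since $F_\lambda\le CN$, replacing $\theta_0$ by $0$, or $1-\theta_0$ by $1$, changes $\mathcal Q$ by $o(1)$.

It remains to bound $\mathcal Q$ at $\theta=0$. At distance $d$ from the center $\sigma^0$ of a cell,
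$$H\le H(\sigma^0)-\gamma d^2/2,\qquad\Psi\le2\Psi(\sigma^0)+2d^2.$$
So $h_x(\lambda)\le H_{2\lambda}(\sigma^0)$, and Lemma 2.4(c) gives $F_{\lambda_0/2}(G)\le CR$ w.h.p.

We have shown that $\mathbb EF_{\lambda_0/4}(J)^k\le C_kR^{Ck}$ for every $k$, with $C$ independent of $k$. Markov's inequality completes the proof. ∎

## 5. Macroscopic estimates

### 5.1 Preliminary lemmas

We use Talagrand's concentration inequality for convex Lipschitz functions of bounded independent variables, Gaussian concentration, and Sudakov's minoration; see [8]. The following bound is a weak form of results in [3, 10]. We include its short proof.

**Lemma 5.1.** *If $X$ has independent centered entries of variance at most $\varsigma^2$, bounded by $b$, then w.h.p. $\|X\|\le R^p(\varsigma\sqrt N+b)$.*

*Proof:* Call a unit vector flat if its nonzero entries have equal absolute values. By sorting the coordinates and summing by parts, every unit vector is a combination of flat vectors with coefficients of total absolute value at most $C\sqrt{\log N}$.

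Let $\mathcal F$ be the largest Euclidean norm of a fiber of $X$. Multiply the entries by independent random signs, and test against $p$ flat vectors whose largest support has size $s$. Given $X$, the result is subgaussian with variance proxy $\mathcal F^2/s$. There are at most $(2N+1)^{ps}$ such choices. By symmetrization,
$$\mathbb E\|X\|\le C(\log N)^{(p+1)/2}\,\mathbb E\mathcal F.$$
Bernstein's inequality gives $\mathbb E\mathcal F^2\le C(N\varsigma^2+b^2\log N)$. Talagrand's inequality concludes the proof. ∎

We quote the following results on the Gaussian model. The original papers state them for minima.

**(G1)** [1] We have $\max H/N\to E_0>2\sqrt{(p-1)/p}$. The expected number of critical points above $(E_0-\varepsilon)N$ is at most $e^{\omega(\varepsilon)N+o(N)}$, where $\omega(\varepsilon)\to0$ as $\varepsilon\to0$.

**(G2)** [1] By the Kac–Rice formula, the intensity of the values $u$ of local maxima is proportional to
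$$e^{-u^2/2N}\,\mathbb E\big[\det(y-\Gamma);\ \Gamma<y\big],\qquad y=pu/N.$$
Here $\Gamma$ is a GOE matrix of size $N-1$ with limiting spectral edge $a_p=2\sqrt{p(p-1)}$, and $\Gamma-y$ represents the Hessian. The same formula holds with restrictions on the spectrum of the Hessian. By rotation invariance, the location of the point is uniform on $S_N$ under this intensity.

**(G3)** [14, Theorem 1 and Proposition 3] The process $\xi_N$, formed with all critical points instead of local maxima, converges to the Poisson process with intensity $e^{-c_pu}\mathrm du$. The density of its intensity converges locally uniformly to $e^{-c_pu}$.

*Proof of Lemma 2.4:* **1. The Hessian.** Choose $\gamma'>0$ with $pE_0>a_p+5\gamma'$. For $y\ge a_p+4\gamma'$, put $g(r)=\log\max(y-r,2\gamma')$. By Gaussian concentration, $\operatorname{Tr}g(\Gamma)$ is subgaussian about its mean, with bounded variance proxy. Also, the largest eigenvalue $\mu_1$ of $\Gamma$ exceeds $a_p+2\gamma'$ with probability at most $e^{-cN}$. By Cauchy–Schwarz,
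$$\mathbb E[\det(y-\Gamma);\ y-2\gamma'<\mu_1<y]\le Ce^{\mathbb E\operatorname{Tr}g(\Gamma)-cN/2}\le Ce^{-cN/2}\,\mathbb E[\det(y-\Gamma);\ \mu_1<y].$$
By (G1) and (G2), for small $\varepsilon$, w.h.p. every local maximum above $(E_0-\varepsilon)N$ has Hessian at most $-2\gamma'$.

W.h.p. $|H|\le(E_0+o(1))N$, so the third derivatives are $O(N^{-1/2})$. Therefore $\operatorname{Hess}H\le-\gamma'$ on a ball of radius $c\sqrt N$ around each of these maxima. For small $\varepsilon'$, we have $H<(E_0-\varepsilon')N$ on the boundaries of the balls. Every component of $\{H\ge(E_0-\varepsilon')N\}$ contains a local maximum, so it lies in one of the balls. This proves the first part of (b).

**2. The intensity.** By step 1, w.h.p. all critical points above $(E_0-\varepsilon')N$ are local maxima. So (G3) gives the convergence in (a).

Let $\nu_N$ be the density of the intensity of $\xi_N$. Its integral over each bounded interval converges to that of $e^{-c_pu}$: the upper bound is (G3), and the lower bound is Fatou's lemma. The function $\det(y-\Gamma)\mathbf 1_{\Gamma<y}$ is jointly log-concave in $(y,\Gamma)$. By (G2) and Prékopa's theorem, $\nu_N$ is log-concave. Hence $\log\nu_N(u)\to-c_pu$ locally uniformly. Bounding $\log\nu_N$ by a supporting line at $0$ proves (a).

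**3. The penalty.** Let $\sigma=\sqrt Nz/|z|$, where $z$ is a standard Gaussian vector. Since $\Psi$ is convex, Jensen's inequality conditional on $\sigma$ gives
$$\mathbb Ee^{\Psi(\sigma)/16}\le\mathbb Ee^{\Psi(z\sqrt N/\mathbb E|z|)/16}\le(1+e^{-R^2/4})^N\le2.$$
Put $w(u)=\min(e^{2c_pu},e^{c_pu/2})$. By (a) and (G2), the sum of $w(H-m_N)e^{\Psi/16}$ over the local maxima has bounded expectation. If $4c_p\lambda'\le1/16$, Markov's inequality shows that w.h.p.
$$\sum_\sigma w\big(H_{2\lambda'}(\sigma)-m_N\big)\le e^R.$$
In particular $H_{2\lambda'}\le m_N+2R/c_p$ at every local maximum of $H$, and (c) follows.

Take also $\lambda'\le\min(\gamma'/4,\varepsilon'/2)$. On the ball around a local maximum $\sigma^0$ from step 1, we have $H_{\lambda'}\le H_{2\lambda'}(\sigma^0)$, as in Section 4.3. Outside these balls, $H_{\lambda'}\le m_N$. This completes (b). ∎

### 5.2 Comparison for bounded entries

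For $\sigma,v\in S_N$ with $v\perp\sigma$, and $0\le\kappa\le1$, put
$$U_\kappa(\sigma,v)=H(\sigma)+\kappa\operatorname{Hess}H(\sigma)(v,v)=N^{-\frac{p-1}2}\langle J,T\rangle,$$
where
$$T=(1-p\kappa)\sigma^{\otimes p}+\kappa\,\frac{\mathrm d^2}{\mathrm dr^2}(\sigma+rv)^{\otimes p}\Big|_{r=0}.$$
Thus $|U_\kappa|\le C\sqrt N\|J\|$. By Lemma 2.4(b), we can fix a small $\kappa_0>0$ such that, for $J=G$, w.h.p.
$$\sup U_{\kappa_0}\le(E_0-3\kappa_0\gamma'/4)N.\tag{5.1}$$

The proof of the next lemma treats localized and delocalized coordinates separately. This approach is due to Sawhney and Sellke [11]. Put $L=N^{\eta/10}$.

**Lemma 5.2.** *There is a constant $\lambda_1>0$ with the following property. If $J$ has independent centered entries of variance one, bounded by $2L$, then w.h.p.*
$$\sup U_{\kappa_0}\le(E_0-2\kappa_0\gamma'/3)N,\qquad\max H_{\lambda_1}\le m_N+N^{1-\eta/4}.$$

*Proof:* We treat $V=U_\kappa+\lambda\Psi$ for $(\kappa,\lambda)=(\kappa_0,0)$ and for $(\kappa,\lambda)=(0,\lambda_1)$. Put $r_i^2=\sigma_i^2+v_i^2$ and
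$$B=\{i:r_i>N^\eta\},\qquad B_0=\{i:r_i>N^{1/2-3\eta}\}.$$
Then $B_0\subset B$, $|B|\le2N^{1-2\eta}$ and $|B_0|\le2N^{6\eta}$.

**1. Removing a block.** Let $T'$ be $T$ with the entries in $B^p$ set to zero, and define $V'$ with $T'$ in place of $T$. By Hoeffding's inequality, a net and a union bound, w.h.p. all these blocks of $J$ have injective norm at most $LRN^{1/2-\eta}$. Hence
$$\sup|V-V'|\le N^{1-\eta/2}.\tag{5.2}$$

For a fixed set $B_0$, let $X_{B_0}(J)$ be the supremum of $V'$ over the pairs $(\sigma,v)$ that give this set. It is convex and $C\sqrt N$-Lipschitz in $J$. Talagrand's inequality and a union bound show that, w.h.p.,
$$X_{B_0}\le\mathbb EX_{B_0}+N^{1-\eta}\quad\text{for all }B_0.$$
It suffices to bound the expectation for each fixed $B_0$.

**2. Replacement.** Let $\hat J$ be obtained from $J$ by making Gaussian all entries with at least two indices outside $B_0$. If $\alpha$ is such an entry and $T'_\alpha\ne0$, then one index lies outside $B$ and another lies outside $B_0$. So
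$$N^{-\frac{p-1}2}|T'_\alpha|\le CN^{-2\eta},\qquad N^{-(p-1)}\sum_\alpha(T'_\alpha)^2\le CN.$$
Using a net for each choice of $B$, we can restrict the supremum to $e^{CN\log N}$ pairs, with error at most $1$.

Apply Lemma 4.1 and (4.2), interpolating only the entries to be replaced, with $k=1$ and
$$h=N^{\eta/2}V',\qquad t=N^{\eta/2-(p-1)/2}(|T'_\alpha|+1).$$
Here $\sum_\alpha\mathcal E_\alpha\le CL^3N^{1-\eta/2}$. Also, $N^{-\eta/2}F$ differs from the positive part of the supremum by at most $CN^{1-\eta/2}\log N$. Integrating over $[N^{-A},1-N^{-A}]$, with $A$ a large constant, gives
$$\mathbb EX_{B_0}(J)\le\mathbb EX_{B_0}(\hat J)_++N^{1-\eta/3}.\tag{5.3}$$
Since (5.2) also holds for $\hat J$, it remains to bound $\sup V$ for $\hat J$ w.h.p.

**3. Rotation.** The entries of $\hat J$ with exactly one index outside $B_0$ form an $n\times d$ matrix $\mathsf A$, where $n=N-|B_0|$ and $d=p|B_0|^{p-1}\le CN^{0.06}$. Let $\mathsf A'$ be an independent Gaussian matrix of the same size.

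By Hoeffding's inequality, w.h.p. $\|\mathsf A^T\mathsf A-nI\|\le dL^2R\sqrt N$, and likewise for $\mathsf A'$. By polar decomposition there is an orthogonal map $O$, depending only on $\mathsf A,\mathsf A'$ and fixing the coordinates in $B_0$, such that $\|\mathsf A-O\mathsf A'\|\le CdL^2R$.

The Gaussian part of $\hat J$ is invariant in law under $O^{\otimes p}$, and the block $B_0^p$ has norm at most $2L|B_0|^{p/2}$. We can therefore couple $\hat J$ with a standard Gaussian tensor $G'$ so that w.h.p.
$$\|\hat J-O^{\otimes p}G'\|\le N^{1/10}.$$
The supremum of $U_{\kappa_0}$ is rotation invariant. So (5.1) and steps 1 and 2 prove the first assertion.

Since $O$ fixes the coordinates in $B_0$, Lemma 2.4(b) for $G'$ and (2.1) also give
$$H^{\hat J}(\sigma)\le m_N+N^{0.7}-\frac{\lambda'}8\sum_{i\in B_0}\sigma_i^2.\tag{5.4}$$

Alternatively, replace $\mathsf A$ by $\mathsf A'$ without rotating, and make the block $B_0^p$ Gaussian. Both matrices have norm at most $2\sqrt N$. Since $p\ge3$, this changes $H$ by at most $C\sum_{B_0}\sigma_i^2+N^{0.6}$. Lemma 2.4(b) now gives
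$$H^{\hat J}(\sigma)\le m_N+N^{0.7}-\lambda'\Psi(\sigma)+C\sum_{i\in B_0}\sigma_i^2.\tag{5.5}$$
A fixed convex combination of (5.4) and (5.5) eliminates the sum over $B_0$. It yields $H^{\hat J}+\lambda_1\Psi\le m_N+N^{0.7}$ for a constant $\lambda_1>0$. Steps 1 and 2 then give the second assertion. ∎

### 5.3 Proof of Lemma 2.5

**1. Truncation.** Write $J=J^{(1)}+J^{(2)}+J^{(3)}$. Here $J^{(1)}_\alpha$ is the standardization of $J_\alpha\mathbf 1_{|J_\alpha|\le L}$, and $J^{(3)}_\alpha=J_\alpha\mathbf 1_{|J_\alpha|>N^{1/2-\eta}}$.

The entries of $J^{(2)}$ are bounded by $2N^{1/2-\eta}$ and have second moments $O(L^{2-2p})$. Their means form a tensor of norm at most $1$. By Lemma 5.1, w.h.p. $\|J^{(2)}\|\le N^{1/2-\eta/6}$.

Each entry of $J^{(3)}$ is nonzero with probability at most $KN^{-p+2p\eta}$. So w.h.p. the indices of its nonzero entries form a set $I$ of size at most $N^{1/10}$. With probability at least $1-N^{-D}$, each index occurs in at most $C_D$ of these entries. On this event Cauchy–Schwarz gives $\|J^{(3)}\|\le C_Ds_*$. Thus w.h.p. $\|J^{(3)}\|\le\sqrt{\varepsilon_NN}$, and by (2.1),
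$$|H^{J^{(3)}}(\sigma)|\le\sqrt{\varepsilon_N}\sum_{i\in I}\sigma_i^2\le\sqrt{\varepsilon_N}\,\big(8\Psi(\sigma)+4R^2N^{1/10}\big).$$

**2. Parts (a) and (b).** Apply Lemma 5.2 to $J^{(1)}$. With step 1, this proves (b) for $\lambda_0\le\lambda_1/2$ and $c_0=\eta/7$. Applying (b) to $\pm J$ gives $|H|\le(E_0+o(1))N$.

We also obtain $\sup U_{\kappa_0}\le(E_0-\kappa_0\gamma'/2)N$. Hence $\operatorname{Hess}H\le-\gamma'/4$ wherever $H\ge(E_0-\kappa_0\gamma'/4)N$. Changing two entries changes $H$ by $o(N)$ and its Hessian by $o(1)$. So (a) holds with $\gamma=\gamma'/8$ and $\varepsilon_0=\kappa_0\gamma'/8$.

**3. Part (c).** It suffices to consider dyadic $\Delta\in[\Delta_0,N]$, since there are at most $e^{C_2N}$ cells. Put $\tau=\Delta/N$, and let $G$ be independent of $J$. The tensor $(J+\sqrt\tau G)/\sqrt{1+\tau}$ is admissible after enlarging $K$ and $\varepsilon_N$ by constant factors. By (b), w.h.p.
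$$H_{\lambda_0}+\sqrt\tau H^G\le\sqrt{1+\tau}\,(m_N+\Delta_0)\le m_N+C\Delta.\tag{5.6}$$
So, for $J$ in an event of high probability, (5.6) has conditional probability at least $1/2$.

In each cell counted in (c), choose a point with $H_{\lambda_0}\ge m_N-\Delta$. For even $p$, keep one cell from each antipodal pair. Let $\mathcal K$ be the number of chosen points. The cells are separated, so any two chosen points satisfy
$$\mathbb E_G\big(H^G(\sigma)-H^G(\sigma')\big)^2=2N\big(1-(\sigma\cdot\sigma'/N)^p\big)\ge cN.$$
By Sudakov's minoration and Gaussian concentration, the maximum of $H^G$ over these points is at least $c\sqrt{N\log\mathcal K}-C\sqrt N$ with conditional probability at least $3/4$. Comparing with (5.6) gives $\sqrt{\Delta\log\mathcal K}\le C\Delta$, which proves (c). ∎

## References

[1] A. Auffinger, G. Ben Arous, J. Černý, Random matrices and complexity of spin glasses, *Comm. Pure Appl. Math.* 66 (2013).

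[2] A. Bloemendal, L. Erdős, A. Knowles, H.-T. Yau, J. Yin, Isotropic local laws for sample covariance and generalized Wigner matrices, *Electron. J. Probab.* 19 (2014).

[3] M. T. Boedihardjo, Injective norm of random tensors with independent entries, preprint (2024).

[4] P. Carmona, Y. Hu, Universality in Sherrington–Kirkpatrick's spin glass model, *Ann. Inst. H. Poincaré Probab. Statist.* 42 (2006).

[5] S. Chatterjee, A simple invariance theorem, preprint (2005).

[6] Y. Cheng, S.-H. Liu, Q.-M. Shao, J.-Y. Xu, Critical-window fluctuations and disorder universality for the Sherrington–Kirkpatrick model, arXiv:2609.07446.

[7] A. Knowles, J. Yin, Anisotropic local laws for random matrices, *Probab. Theory Related Fields* 169 (2017).

[8] S. Boucheron, G. Lugosi, P. Massart, *Concentration Inequalities*, Oxford University Press, 2013.

[9] J. O. Lee, J. Yin, A necessary and sufficient condition for edge universality of Wigner matrices, *Duke Math. J.* 163 (2014).

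[10] N. H. Nguyen, P. Drineas, T. D. Tran, Tensor sparsification via a bound on the spectral norm of random tensors, *Inf. Inference* 4 (2015).

[11] M. Sawhney, M. Sellke, Free energy universality of spherical spin glasses, preprint (2024).

[12] A. Soshnikov, Universality at the edge of the spectrum in Wigner random matrices, *Comm. Math. Phys.* 207 (1999).

[13] E. Subag, The complexity of spherical $p$-spin models—a second moment approach, *Ann. Probab.* 45 (2017).

[14] E. Subag, O. Zeitouni, The extremal process of critical points of the pure $p$-spin spherical spin glass model, *Probab. Theory Related Fields* 168 (2017).

[15] J. Yin, The local circular law III: general case, *Probab. Theory Related Fields* 160 (2014).
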